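# Expanders arising from bounded-degree graphs definable over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an algebraic regularity lemma for graphs of bounded degree. In large characteristic, the union of $r$ random members of a definable family of bounded-degree graphs on $\mathbb F_q$ is regular with the optimal spectral error $O(\sqrt r)$, uniformly in $q$, unless part of the family comes from the affine group or an elliptic curve. We use this to classify the polynomials $f$ such that almost every set $B$ of a given bounded size satisfies $|f(A,B)|\gg\min(q,|A||B|)$ for all sets $A$ larger than a constant.

## 1. Introduction

### 1.1. Historical overview and the statement of results

Tao [Ta1] showed that a dense graph definable over $\mathbb F_q$ splits into boundedly many definable quasirandom pieces. Hrushovski, Pillay and Starchenko [PS], and Tao [Ta2] removed his restriction on the characteristic. Džamonja and Tomašić [DT] recast the result as convergence to stepfunctions, and Chevalier and Levi [CL] treated hypergraphs. These statements are empty for sparse graphs, and finding a sparse version is proposed in [DT, §1.6].

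We treat graphs whose degree stays bounded as $q\to\infty$. Let $F=\mathbb F_q$, and let $T\subseteq F^e$ and $E\subseteq F\times F\times T$ be definable, with $T\ne\emptyset$. Each fibre $E_t$ is a bipartite graph, with matrix $U_t(y,x)=1_E(x,y,t)$. We study the multigraph $E_{t_1}\sqcup\dots\sqcup E_{t_r}$ for a typical tuple of parameters.

There is an evident obstruction. If $E_t$ is the graph of $x\mapsto a(t)x+b(t)$, then amenability of the affine group produces small sets spanning many edges. The same happens for translations of an elliptic curve, and it persists after algebraic changes of the variables $x$ and $y$. We say that such families are *of affine type* (Definition 2.4). They turn out to be the only obstruction.

**Theorem 1.1 (Algebraic regularity in bounded degree).** *For every $M$ there is a constant $C$ with the following property. Suppose that $F$ has characteristic at least $C$, that $T$ and $E$ have complexity at most $M$, and that every $E_t$ has maximum degree at most $M$. Then at least one of the following holds.*

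1. *(Affine structure.) There is a family of correspondences $V$ of affine type, of complexity at most $C$, of degree less than $\operatorname{char}F$ and of dimension $\dim T+1$, such that $|E\cap V|\ge q|T|/C$.*

2. *(Regularity.) There is a partition of $F$ into at most $C$ sets $X_i$ of complexity at most $C$ with the following property. Let $P$ be the operator that averages over each $X_i$. For every $r\ge2$, all but a proportion $Cr^3q^{-1/(256\log r)}$ of the tuples in $T^r$ satisfy*
$$\|U-PUP\|\le C\sqrt r,\qquad\text{where } U=U_{t_1}+\dots+U_{t_r}.$$

In case (2), the number $e(A,B)$ of edges between any $A\subseteq X_i$ and $B\subseteq X_j$ satisfies
$$\Big|\,e(A,B)-\frac{e(X_i,X_j)}{|X_i||X_j|}|A||B|\,\Big|\le C\sqrt{r|A||B|}.$$
The order $\sqrt r$ is that of a Ramanujan graph. It cannot be lowered, as a vertex and its neighbourhood show. In case (1), even an error $o(r)$ is impossible (Proposition 6.2).

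### 1.2. Expander polynomials

Tao's lemma was designed to prove that a polynomial which is neither additive nor multiplicative has $|f(A,B)|\gg q$ when $|A||B|\ge Cq^{2-1/8}$. Theorem 1.1 allows one of the sets to be bounded, and gives the largest possible expansion of the other.

**Theorem 1.2.** *For every $d$ there is a constant $C$ with the following property. Let $\operatorname{char}F>d$, and let $f\in F[x,t]$ have degree at most $d$. Suppose that $f$ is not of the form*
$$f(x,t)=Q\big(c(t)\,(a(t)R(x)+b(t))^m\big)\tag{1.1}$$
*with $m\ge1$ and polynomials $Q,R,a,b,c$ over $\overline F$. Then, for every $r\geq 2$, all but a proportion $Cr^3q^{-1/(256\log r)}$ of the $r$-element sets $B\subseteq F$ satisfy*
$$|f(A,B)|\ge C^{-1}\min(q,|A||B|)\qquad\text{for every }A\subseteq F\text{ with }|A|\ge C.$$

*Conversely, suppose that $f$ has the form (1.1) and that $q$ is large in terms of $d,r,\ell$. Then for every $r$-element set $B$ there is a set $A$ with $\ell\le|A|\le O_{d,r,\ell}(1)$ and $|f(A,B)|\le4d|A|$.*

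Some sets $B$ must be excluded, since $B$ and the coefficients of $f$ may lie in a proper subfield.

### 1.3. Novelty in the paper

General matrix concentration, in the tradition of Alon and Roichman [AR, Tr], gives an error $O(\sqrt{r\log q})$, which says nothing for bounded $r$. Bounded random generating sets are known to expand in groups of Lie type of bounded rank, by Bourgain and Gamburd [BG] and Breuillard, Green, Guralnick and Tao [BGGT]; see also [BB]. Those proofs use product theorems in an ambient algebraic group, and a family such as $x\mapsto x^2+tx$ lies in no such group. Caprace and Kassabov [CK] obtain expanders from particular polynomial automorphisms by means of property (T). To our knowledge, Theorem 1.1 is the first criterion for general algebraic families.

The classification results of [BT, Ta1] need both sets to be large. The unbalanced theorem of Bays and Zou [BZ] over $\mathbb C$ needs $|B|\ge|A|^\varepsilon$. We know of no earlier classification for bounded $B$. Its exceptional class is strictly larger than Tao's (Example 7.1).

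The proof has three ingredients.

1. **A Tits alternative for families of correspondences** (Theorem 3.1). Outside the affine case, the graph generated by $r$ generic members has average degree bounded independently of $r$ on every finite set. The generic graph of a single correspondence was studied by Krishnamoorthy [Kr]. Our use of ramification is related to work of Odoni [Od] and Cohen [Co], and the Möbius case is a ping-pong argument after Tits [Ti]. A trace computation in the manner of [BS, SX] then shows that few eigenvalues exceed $C\sqrt r$.

2. **Mixing of pairs of edges** (Proposition 5.2). This comes from the dense regularity lemma and a group configuration. The use of a group configuration for such constraints is Hrushovski's idea, carried out in [DT, §8].

3. **Removal of the remaining large eigenvalues** (Section 6). For groups this is usually done by a multiplicity bound [SX], which is unavailable here. We instead expose the parameters one at a time and follow a hierarchy of spectral subspaces. The argument recalls layered induction [ABKU] and the moving barriers of [BSS].

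### 1.4. Future work

The parameter space may have any dimension, but our vertex set is the line. Vertex sets of higher dimension would need a different Tits alternative. We also do not treat wildly ramified families or fields with powers of Frobenius.

## 2. Background: Definable sets and correspondences

### 2.1. Counting

Write $p=\operatorname{char}F$ and $k=\overline F$. A subset of $F^n$ has *complexity at most $M$* if $n\le M$ and it is defined by a ring formula of length at most $M$ with parameters. An algebraic set over $k$ has complexity at most $M$ if it is given by at most $M$ equations of degree at most $M$ in at most $M$ variables.

From now on, "bounded", $O$, $\ll$ and $C$ refer to constants depending only on $M$, and "definable" means definable with bounded complexity. We may assume that $q$ exceeds any given bounded quantity.

Matrices are real. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_\alpha$ for the Schatten norms, and $|\cdot|_1$ for the sum of the absolute values of the entries.

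**Fact 2.1** ([CDM]). *A non-empty definable set $X$ has $(\mu+O(q^{-1/2}))q^n$ elements, where $(n,\mu)\in\mathbb N\times\mathbb Q_{>0}$ lies in a finite set depending only on the complexity. In a definable family, the parameters giving a specified $(n,\mu)$ form a definable set. Moreover, $X$ lies in an algebraic set of bounded complexity and dimension $n$.*

We write $n=\dim X$. We also use the elementary bound $\delta q^n$ for the number of $F$-points on an affine variety of dimension $n$ and degree $\delta$.

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. If $\dim X=n$, some irreducible variety of dimension $n$ and bounded complexity contains $\gg q^n$ points of $X$. We call a generic point of such a variety, taken in $\Omega$, a *generic point of $X$*. By counting, it lies on every algebraic set of bounded complexity containing $X$. If a coordinate projection has bounded fibres on $X$, then the image of the generic point still has transcendence degree $n$.

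We need the dense regularity lemma in the following form. The deduction is the self-improvement argument of [Ta2].

**Lemma 2.2.** *Let $X\subseteq F^a\times F^a$ be definable. There are a partition of $F^a$ into boundedly many definable sets and a bounded function $h$, constant on products of cells, with $\|1_X-h\|_4\ll q^{a-1/4}$.*

*Proof.* By [DT, Theorem 5.5], there is such a stepfunction $h$, with values in a fixed finite set, for which $R=1_X-h$ has normalised cut norm $O(q^{-1/12})$. The cut norm controls the four-cycle density [Lo, Lemma 8.12], so
$$\|R\|_4^4=\sum_{u,u'}(RR^*)(u,u')^2=o(q^{4a}).$$
By Fact 2.1, $(RR^*)(u,u')=q^a(\gamma(u,u')+O(q^{-1/2}))$, where $\gamma$ has definable level sets and takes values in a fixed finite set. The set where $\gamma\ne0$ therefore has $o(q^{2a})$ elements, and hence $O(q^{2a-1})$ elements. It follows that the sum is $O(q^{4a-1})$. ∎

### 2.2. Families of correspondences

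For a tuple $a$ in $\Omega$, let $\operatorname{acl}(a)$ be the algebraic closure of $k(a)$. Independence means algebraic independence, over $k$ unless stated otherwise. If $a$ and $b$ are independent over $c$, then $\operatorname{acl}(a,c)\cap\operatorname{acl}(b,c)=\operatorname{acl}(c)$.

**Definition 2.3.** A *family of correspondences* is an irreducible variety $V\subseteq\mathbb A^1\times\mathbb A^1\times\mathbb A^e$ over $k$ whose generic point $(x,y,t)$ satisfies $x,y\notin\operatorname{acl}(t)$ and $y\in\operatorname{acl}(x,t)$. Its *base* $S$ is the locus of $t$. Its *degree* is the larger of $[k(x,y,t):k(x,t)]$ and $[k(x,y,t):k(y,t)]$.

**Definition 2.4.** Consider pairs $(\mathcal C,G)$ over $k$ of two kinds: $\mathbb P^1$ with the group of maps $z\mapsto az+b$, and an elliptic curve with its group of translations. The family $V$ is *of affine type* if, for some such pair, there are $x_1,y_1\in\mathcal C(\Omega)$ and $g\in G(\operatorname{acl}(t))$ with
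$$\operatorname{acl}(x_1)=\operatorname{acl}(x),\qquad \operatorname{acl}(y_1)=\operatorname{acl}(y),\qquad y_1=gx_1.$$

The definition is symmetric in $x$ and $y$. It includes the constant families, for which $y\in\operatorname{acl}(x)$.

**Fact 2.5** (Invariance of the prime-to-$p$ fundamental group [SGA1, XIII]). *Let $K\supseteq k$ be algebraically closed and let $y\notin K$. A Galois extension of $K(y)$ of degree prime to $p$, unramified outside $\mathbb P^1(k)$, is contained in $K\cdot\operatorname{acl}(y)$.*

**Fact 2.6** (Group configuration [EH, §2]). *Let $c,x,y,x',y',h\in\Omega$ be pairwise algebraically independent, with total transcendence degree $3$. Suppose that the dependent triples are exactly*
$$(c,x,y),\quad(c,x',y'),\quad(h,x,x'),\quad(h,y,y').$$
*Then there are a connected one-dimensional algebraic group over $k$ and points $c_1,x_1$ of it such that $c_1$, $x_1$, $c_1x_1$ are interalgebraic over $k$ with $c$, $x$, $y$ respectively.*

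Such a group is $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve.

## 3. The generic graph

Fix a family $V$ of degree $D<p$ with generic point $(x,y,t)$, and put $K=\operatorname{acl}(t)$. Let $t_1,\dots,t_r$ be independent generic points of its base. Put $K_i=\operatorname{acl}(t_i)$ and $K_*=\operatorname{acl}(t_1,\dots,t_r)$.

The *generic graph* $\mathcal G_r$ has a left and a right copy of $\Omega\setminus K_*$ as its vertices. It has an edge of colour $i$ from $x'$ to $y'$ whenever $(x',y',t_i)\in V$. Each such triple is a generic point of $V$, and each vertex meets at most $D$ edges of each colour.

**Theorem 3.1.**

1. *If $V$ is not of affine type, then every subgraph of $\mathcal G_r$ with $n$ vertices has at most $2D^5n$ edges.*
2. *If $V$ is of affine type, then $\mathcal G_r$ has finite subgraphs of average degree $\gg_V r$. Moreover, in Definition 2.4 one can arrange that $k(x,x_1)$ has degree at most $D$ over both $k(x)$ and $k(x_1)$, and likewise for $y,y_1$.*

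Call a sequence of colours *admissible* if terms at distance $1$ or $2$ are always different. A walk is admissible if its sequence of colours is.

**Lemma 3.2.** *Suppose that a bipartite graph on $n$ vertices has at most $D$ edges of each colour at each vertex, and has no non-trivial closed admissible walk starting on the left. Then it has at most $2Dn$ edges.*

*Proof.* In a non-empty subgraph where every vertex meets at least three colours, an admissible walk can be continued until a left vertex repeats. So every non-empty subgraph has a vertex of degree at most $2D$. Remove such vertices one by one. ∎

### 3.1. Moving ramification

Let $N$ be the normal closure of $K(x,y)$ over $K(y)$. It is Galois of degree dividing $D!$, and this is prime to $p$.

**Definition 3.3.** The family $V$ *branches over $y$* if some $\sigma\in\operatorname{Gal}(N/K(y))$ with $\sigma x\notin\operatorname{acl}(x)$ fixes a place of $N/K$ at which $y$ takes a value in $K\setminus k$. Branching over $x$ is defined symmetrically.

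**Proposition 3.4.** *If $V$ branches over $y$, then $\mathcal G_r$ has no non-trivial closed admissible walk starting on the left.*

*Proof.* Let $z_0,\dots,z_n$ be an admissible walk with colours $i_1,\dots,i_n$, where $n\ge1$ and $z_0$ is on the left. Put $\Lambda=\operatorname{acl}(K_*,z_0)$. We prove the following statement by induction on $n$. It implies that $z_n\ne z_0$.

> $(\ast)$ Some automorphism of $\Lambda$ over $K_*(z_1,\dots,z_n)$ sends $z_0$ outside $\operatorname{acl}(z_0)$.

The plan is to find a place at which the first edge ramifies and the later edges do not. The induction hypothesis, read backwards along the walk, supplies the freedom needed to avoid later ramification.

**Step 1.** Let $\mathcal P$ be the set of $K_*$-places $\pi:\Lambda\to K_*\cup\{\infty\}$ such that $\pi(z_1)\in K_{i_1}\setminus k$ and some $\sigma\in\operatorname{Aut}(\Lambda/K_*(z_1))$ satisfies
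$$\pi\sigma=\pi,\qquad \sigma z_0\notin\operatorname{acl}(z_0).$$
This set is non-empty. Indeed, we may apply Definition 3.3 to the first edge, extend the constants to $K_*$, and lift to $\Lambda$ by surjectivity of decomposition groups. If $\tau$ is an automorphism of $\Lambda$ over $K_*(z_0,z_1)$ and $\pi\in\mathcal P$, then $\pi\tau\in\mathcal P$, as witnessed by $\tau^{-1}\sigma\tau$.

Say that $\pi$ is *blocked at $j$*, for $1\le j<n$, if $\pi(z_j)\in K_{i_{j+1}}\cup\{\infty\}$. We shall use the following observation. If $L\subseteq K_*$ is algebraically closed and $\pi(z)\notin L\cup\{\infty\}$, then $\pi$ restricts to an $L$-embedding of $\operatorname{acl}(L,z)$, because its valuation is trivial on $L(z)$.

**Step 2.** Suppose that some $\pi\in\mathcal P$ is nowhere blocked, and take the corresponding $\sigma$. If $\sigma$ fixes $z_j$ with $j<n$, then it preserves $\operatorname{acl}(t_{i_{j+1}},z_j)$. The place $\pi$ is injective on this field, so $\pi\sigma=\pi$ forces $\sigma z_{j+1}=z_{j+1}$. Since $\sigma$ fixes $z_1$, we obtain $(\ast)$. This covers the case $n=1$.

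**Step 3.** Suppose instead that every place in $\mathcal P$ is blocked somewhere. Choose $\pi$ whose first blocked index $\ell$ is as large as possible. We have $\ell\ge2$, since $K_{i_1}\cap K_{i_2}=k$. As $\pi$ is not blocked at $\ell-1$, it embeds $\operatorname{acl}(t_{i_\ell},z_{\ell-1})$. Hence
$$\pi(z_\ell)\in K_{i_{\ell+1}}\setminus k.$$

Let $j$ be the odd member of $\{\ell-2,\ell-1\}$. The reversed walk $z_{j+1},z_j,\dots,z_0$ starts on the left and has length less than $n$. By induction, there is an automorphism $\tau$ of $\Lambda$ over $K_*(z_0,\dots,z_j)$ with
$$\tau z_{j+1}\notin\operatorname{acl}(z_{j+1}).\tag{3.1}$$

Put $L=\operatorname{acl}(t_{i_{j+1}},\dots,t_{i_\ell})$. By admissibility, $L$ is independent from $K_{i_{\ell+1}}$, so $\pi(z_\ell)\notin L$. Thus $\pi$ embeds the field $\operatorname{acl}(L,z_\ell)=\operatorname{acl}(L,z_j)$, which is preserved by $\tau$. In particular, $\pi(\tau z_m)\notin L\cup\{\infty\}$ for $j\le m\le\ell$.

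It follows that $\pi\tau\in\mathcal P$ is not blocked before $\ell$. By maximality it is blocked at $\ell$. So $\pi(z_\ell)$ and $\pi(\tau z_\ell)$ both lie in $K_{i_{\ell+1}}$. They are interalgebraic over $L$, and hence over $k$ by independence. Pulling back along the embedding gives
$$\operatorname{acl}(\tau z_\ell)=\operatorname{acl}(z_\ell).$$
If $j=\ell-1$, this contradicts (3.1). If $j=\ell-2$, it gives
$$\tau z_{\ell-1}\in\operatorname{acl}(t_{i_\ell},z_{\ell-1})\cap\operatorname{acl}(t_{i_{\ell-1}},z_{\ell-1})=\operatorname{acl}(z_{\ell-1}),$$
where membership of the second field holds because $\tau$ fixes $z_{\ell-2}$. This again contradicts (3.1). ∎

### 3.2. Families that do not branch

**Lemma 3.5.** *Suppose that $V$ branches over neither $x$ nor $y$. Then there are a smooth projective curve $\mathcal C$ over $k$, points $x_1,y_1\in\mathcal C(K(x,y))$ interalgebraic over $k$ with $x,y$ respectively, and $g\in\operatorname{Aut}(\mathcal C_K)$ with $y_1=gx_1$. The degree bounds in Theorem 3.1(2) hold. If $y\in K(x)$, then $y\in k(y_1)$.*

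*Proof.* Let $H$ be the subgroup of $\operatorname{Gal}(N/K(y))$ generated by the stabilisers of the places at which $y$ takes a value in $K\setminus k$. It is normal, and Fact 2.5 gives $N^H\subseteq K\cdot\operatorname{acl}(y)$. Each generator of $H$ preserves $N\cap\operatorname{acl}(x)$, so the orbit $Hx$ lies in $\operatorname{acl}(x)$.

Let $x^*$ be the tuple of elementary symmetric functions of this orbit. The stabiliser of $x$ preserves $Hx$, so
$$x^*\in\operatorname{acl}(x)\cap K(x,y)\cap K\cdot\operatorname{acl}(y).$$
Also, $x$ has degree at most $D$ over $k(x^*)$. Construct $y^*$ symmetrically. If $y\in K(x)$, then $y^*=y$.

The field $L=K(x^*,y^*)$ lies in $K\cdot\operatorname{acl}(x)$. It is separable over $K(x^*)$, since $K(x,y)/K(x^*)$ is a tower of two extensions of degree less than $p$. As $K$ and $\operatorname{acl}(x)$ are linearly disjoint over $k$, Galois theory gives $L=KL_1$ for a finite extension $L_1\subseteq\operatorname{acl}(x)$ of $k(x^*)$. Similarly, $L=KL_2$ with $k(y^*)\subseteq L_2\subseteq\operatorname{acl}(y)$.

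The smooth projective curves with function fields $L_1$ and $L_2$ become isomorphic over $K$. By specialisation they are isomorphic over $k$. Identify both with $\mathcal C$, and write $L_1=k(x_1)$ and $L_2=k(y_1)$. The equality $K(x_1)=K(y_1)$ gives $g$. Finally, $[k(x,x_1):k(x)]=[K(x,x_1):K(x)]\le D$, and $x$ has degree at most $D$ over $k(x_1)\supseteq k(x^*)$. The same holds for $y$. ∎

**Lemma 3.6.** *Let $g_i\in\mathrm{PGL}_2(K_i)$ satisfy $g_i\mathbb P^1(k)\cap\mathbb P^1(k)=\emptyset$. If $i_1,\dots,i_n$ is admissible and $n\ge1$, then every word $w=g_{i_n}^{\pm1}\cdots g_{i_1}^{\pm1}$ satisfies $w\mathbb P^1(k)\cap\mathbb P^1(k)=\emptyset$.*

*Proof.* We use induction on $n$. The case $n=1$ is the hypothesis. If the case $n=2$ failed, the intermediate point would lie in $\mathbb P^1(K_{i_1}\cap K_{i_2})=\mathbb P^1(k)$, contrary to the hypothesis.

For $n\ge3$, some colour $i$ in the word differs from both $i_1$ and $i_n$. Write
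$$w=w_mg_i^{\pm1}w_{m-1}\cdots g_i^{\pm1}w_0,$$
where the $w_j$ are non-empty and do not involve $i$.

Represent $g_i$ by a matrix of determinant $1$. Some entry is not in $k$, so there is a $k$-place of $K_i$, with values in $k\cup\{\infty\}$, at which this entry has a pole. After rescaling, both $g_i$ and $g_i^{-1}$ reduce to matrices of rank one over $k$. By independence, the place extends to $K_*$ so as to be the identity on all the other $K_j$.

Now $g_i^{\pm1}$ sends every point whose reduction is outside $\mathbb P^1(k)$ to a point whose reduction is inside. Each $w_j$ commutes with reduction. By induction, it sends points whose reduction is inside $\mathbb P^1(k)$ to points whose reduction is outside. So $w$ sends each point of $\mathbb P^1(k)$ to a point whose reduction is outside. ∎

*Proof of Theorem 3.1.* If $V$ branches over either variable, the bound in (1) follows from Lemma 3.2 and Proposition 3.4. Otherwise apply Lemma 3.5. There are three cases in which $V$ is visibly of affine type:

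- $\mathcal C$ has genus at least $2$. Then $g$ is defined over $k$, so the family is constant. We may take $x$ for both $x_1$ and $y_1$ in Definition 2.4.
- $\mathcal C$ has genus $1$. Then $g$ is a translation composed with an automorphism over $k$.
- $\mathcal C=\mathbb P^1$ and $g$ sends some $k$-point to a $k$-point. We move both points to $\infty$.

In these cases the degree bounds in (2) hold.

There remains the case $\mathcal C=\mathbb P^1$ with $g\mathbb P^1(k)\cap\mathbb P^1(k)=\emptyset$. We prove the bound in (1) here. The conjugates of $g$ over $k(t)$ are its conjugates over $k(t,x)$, and each is determined by the corresponding conjugate of $(x_1,y_1)$. Since $(y,x_1,y_1)$ has degree at most $D^3$ over $k(t,x)$, there are at most $D^3$ of them.

For each edge $(x',y')$ of colour $i$, choose a $k$-isomorphism $\operatorname{acl}(t,x)\to\operatorname{acl}(t_i,x')$ sending $(x,y,t)$ to $(x',y',t_i)$. Let $x_1',y_1',g'$ be the images of $x_1,y_1,g$. Split the edges of the given subgraph into $D^3$ classes, within each of which $g'$ depends only on the colour.

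Within one class, replace each edge $(x',y')$ by an edge from $(x',x_1')$ to $(y',y_1')$. The new graph has at most $Dn$ vertices. A closed admissible walk in it would give a word as in Lemma 3.6 that fixes a point outside $\mathbb P^1(K_*)$. Such a word is the identity, which that lemma forbids. By Lemma 3.2, each class has at most $2D^2n$ edges. This proves (1).

Now let $V$ be of affine type, with any data as in Definition 2.4. Transport $g$ to $g_i\in G(K_i)$ by a $k$-isomorphism $K\to K_i$ sending $t$ to $t_i$. Take $\Psi\subseteq G(K_*)$ from Lemma A.2, and a point $\xi$ of $\mathcal C$ generic over $K_*$. Whenever $\psi,g_i\psi\in\Psi$, extend the isomorphism by $x_1\mapsto\psi\xi$. The image of $(x,y)$ is an edge of colour $i$, whose ends correspond to $\psi\xi$ and $g_i\psi\xi$ under fixed finite-to-finite correspondences. We obtain $\gg_Vr|\Psi|$ edges on $\ll_V|\Psi|$ vertices.

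For large $r$ this violates the bound in (1). So $V$ branches over neither variable and falls under one of the three cases listed above. This completes (2). ∎

## 4. A weak regularity lemma

We return to finite fields, and work under the following hypothesis until the end of Theorem 6.1.

**Assumption 4.1.** The sets $T$ and $E$ are definable, $s=\dim T$, and every $E_t$ has maximum degree at most $M$. The set $E$ lies in an algebraic set of bounded complexity and dimension at most $s+1$. Its components of dimension $s+1$, denoted $V_l$, are families of correspondences of degree less than $p$, none of affine type.

Let $t_1,\dots,t_r$ now be independent uniform elements of $T$. Let $P$ be the averaging operator of a partition of $F$ into boundedly many sets, and put $R_t=U_t-PU_tP$. The next lemma shows that few singular values of $\sum R_{t_i}$ are much larger than $\sqrt r$.

**Lemma 4.2.** *If $n\ge1$, $r^{n+1}\le q$ and $j\le r$, then*
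$$\mathbb E\,\|R_{t_1}+\dots+R_{t_j}\|_{2n}^{2n}\le q\,(Cr)^n.$$

*Proof.* For $V=V_l$, let $S^\circ$ be the smooth locus of its base. Let $V^\circ\subseteq V$ be the open set over $S^\circ$ on which both projections to $\mathbb A^1\times S^\circ$ are étale. It is non-empty because the degree is less than $p$, and its complement has bounded complexity.

Only $O(q^s)$ points of $E$ lie in no $V_l^\circ$. Together with the terms $PU_{t_i}P$, they contribute a matrix of norm $O(r)$ and expected rank $O(r)$. Its contribution to the expectation is at most $r(Cr^2)^n$, which is acceptable. By the triangle inequality and positivity of the remaining entries, it suffices to bound the expected number of closed walks of length $2n$ that start on the left and use edges of a single $V^\circ$.

Fix a sequence $w$ of $2n$ colours, and let $I$ be the set of colours in it. Walks with these colours, together with their parameters $(t_i)_{i\in I}$, form an iterated fibre product. It is étale over $\mathbb A^1\times(S^\circ)^I$ by the map recording the first vertex and the parameters. In particular, it is smooth of pure dimension $1+s|I|$.

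Write the locus of closed walks as $Z'\sqcup Z''$, where $Z'$ is a union of components of this fibre product and $\dim Z''\le s|I|$. A fibre of a separated étale map of finite type over an irreducible base has at most as many geometric points as the generic fibre. So each fibre of $Z'$ has at most $\gamma_w$ points, where $\gamma_w$ counts the closed walks with colours $w$ at a left vertex of $\mathcal G_r$.

The locus of closed walks is open in an algebraic set defined by $O(n)$ equations of bounded degree. By Bézout's inequality, $|Z''(F)|\le C^nq^{s|I|}$. The expected number of closed walks with colours $w$ is therefore at most $q\gamma_w+C^n$.

By Theorem 3.1, the vertices of a finite subgraph of $\mathcal G_r$ can be ordered so that each has $O(1)$ edges to earlier vertices. Its adjacency matrix is then $L+L^*$, where $L$ has row sums $O(1)$ and column sums $O(r)$. By Fact A.1 its norm is $O(\sqrt r)$, so $\sum_w\gamma_w\le(Cr)^n$. Summing over $w$ gives $q(Cr)^n+(Cr^2)^n$, as required. ∎

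## 5. Pairs of edges and group configuration

**Lemma 5.1.** *Let $t,t',y,y'$ be independent in $\Omega$. Suppose that*
$$(x,y,t),\quad(x',y',t),\quad(z,y,t'),\quad(z',y',t')$$
*are generic points of families that are not of affine type. Then $x,x',z,z'$ are algebraically independent.*

*Proof.* Each of $(x,x')$ and $(z,z')$ has transcendence degree $2$. Suppose that $(z,z')$ has transcendence degree at most $1$ over $\operatorname{acl}(x,x')$.

The pair $(z,z')$ is independent from $(x,x')$ over $(y,y')$. Also $z\notin\operatorname{acl}(y,y')$, since otherwise $z\in\operatorname{acl}(y,y')\cap\operatorname{acl}(y,t')=\operatorname{acl}(y)$ and its family is constant. So the locus of $(z,z')$ over $\operatorname{acl}(x,x',y,y')$ is a curve defined over both $\operatorname{acl}(x,x')$ and $\operatorname{acl}(y,y')$. It is not defined over $k$. Its field of definition therefore contains an element
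$$h\in\big(\operatorname{acl}(x,x')\cap\operatorname{acl}(y,y')\big)\setminus k.$$
If $h\in\operatorname{acl}(x)$, then $x\in\operatorname{acl}(y,y')\cap\operatorname{acl}(y,t)=\operatorname{acl}(y)$, which is excluded. In the same way, $h$ is independent from each of $x'$, $y$ and $y'$.

Thus $y'\in\operatorname{acl}(x,x',y)$. The pair $(x',y')$ now has transcendence degree $1$ over each of $\operatorname{acl}(t)$, $\operatorname{acl}(x,y)$ and $\operatorname{acl}(x,y,t)$. Its locus is consequently defined over $\operatorname{acl}(t)\cap\operatorname{acl}(x,y)$, but not over $k$. This intersection does not contain $x$, so it equals $\operatorname{acl}(c)$ for some $c\in\Omega\setminus k$.

The four triples in Fact 2.6 are dependent, and the entries of each are pairwise independent. Any other triple contains two entries of one of these four and an element outside it. Its algebraic closure therefore contains all six elements. The total transcendence degree is $3$, so Fact 2.6 applies. It shows that the family of $(x,y,t)$ is of affine type, a contradiction. ∎

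For a matrix $\Theta$ indexed by $F\times F$, put
$$\Phi(\Theta)=\mathbb E_t\,U_t\Theta U_t^*,\qquad \Phi^*(\Theta)=\mathbb E_t\,U_t^*\Theta U_t.$$

**Proposition 5.2.** *There is a partition of $F$ into boundedly many definable sets, with averaging operator $P$, having the following property. If $\Theta$ is positive semidefinite and $\Theta P=0$, then $\Phi(\Theta)=\Theta'+\Theta''$, where*
$$\|\Theta'\|\ll\frac{\operatorname{tr}\Theta}{q},\qquad \|\Theta''\|_2\ll q^{-1/8}\|\Theta\|_2+\min\big(q^{-1}|\Theta|_1,\ q^{-1/4}\|\Theta\|_{4/3}\big).$$
*The same holds for $\Phi^*$.*

*Proof.* It suffices to treat $\Phi$, since we can then take a common refinement with the partition for the transposed family.

**Step 1.** Call $(x,y)$ *heavy* if $\{t:(x,y,t)\in E\}$ has dimension $s$. There are $O(q)$ heavy pairs. If they formed a set of dimension $1$, then a generic point of the part of $E$ above them would be a generic point of some $V_l$ with $y\in\operatorname{acl}(x)$. So there are only $O(1)$ heavy pairs.

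Let $W$ be the set of tuples $(t,t',x,x',y,y',z,z')$ with $(x,y),(x',y')\in E_t$ and $(z,y),(z',y')\in E_{t'}$. Write $u=(x,x')$ and $w=(z,z')$. For any matrix $\phi$,
$$\|\Phi(\phi)\|_2^2=|T|^{-2}\sum_W\phi(u)\phi(w).\tag{5.1}$$

Let $W_1$ be the union of the fibres of $(u,w):W\to F^4$ that have dimension greater than $2s-2$. We claim that $\dim W_1\le2s+1$. The projection to $(t,t',y,y')$ has bounded fibres, so $\dim W\le2s+2$. Hence the image of $W_1$ in $F^4$ has dimension at most $3$. If $\dim W_1=2s+2$, a generic point of $W_1$ satisfies the hypotheses of Lemma 5.1 but not its conclusion. This proves the claim.

Let $\Gamma$ be the set of $u$ whose fibre in $W_1$ has dimension $2s$. Then $|\Gamma|\ll q$. By Fact 2.1, there is a bounded set $\Sigma\subseteq F$ outside which every row and column of $\Gamma$ has $O(1)$ elements. Enlarge $\Sigma$ to contain the first coordinates of the heavy pairs.

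**Step 2.** Let $\phi$ vanish on $\Gamma$. The part of (5.1) coming from $W_1$ has a kernel with column sums $O(1)$, and with row sums $O(1/q)$ off $\Gamma$. By Fact A.1, it contributes $O(q^{-1/2}\|\phi\|_2^2)$.

The rest has kernel
$$|T|^{-2}q^{2s-2}\big(\mu(u,w)+O(q^{-1/2})\big),$$
where $\mu$ is a bounded linear combination of indicators of definable sets. Apply Lemma 2.2 to these sets with $a=2$. We obtain boundedly many definable sets $\Delta\subseteq F^2\setminus\Gamma$, independent of $\phi$, such that
$$\|\Phi(\phi)\|_2^2\ll q^{-1/4}\|\phi\|_2^2+q^{-2}\sum_\Delta\langle \phi,1_\Delta\rangle^2.\tag{5.2}$$

**Step 3.** Apply Lemma 2.2 to each $\Delta$ with $a=1$, obtaining stepfunctions $h_\Delta$. Take a common refinement of the resulting partitions in which the points of $\Sigma$ are cells. Put
$$\Theta'=\Phi(\Theta1_\Gamma),\qquad \Theta''=\Phi(\Theta1_{F^2\setminus\Gamma}),$$
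where the products are entrywise.

Since $\Theta P=0$, we have $\langle\Theta,h_\Delta\rangle=0$. Hölder's inequality for Schatten norms gives $|\langle\Theta,1_\Delta\rangle|\ll q^{3/4}\|\Theta\|_{4/3}$. Trivially, $|\langle\Theta,1_\Delta\rangle|\le|\Theta|_1$ as well. The bound for $\Theta''$ follows from (5.2).

The rows and columns of $\Theta$ indexed by $\Sigma$ vanish, and $2|\Theta(x,x')|\le\Theta(x,x)+\Theta(x',x')$. Hence $|\Theta1_\Gamma|_1\ll\operatorname{tr}\Theta$. For $x\notin\Sigma$ we have $\mathbb E_tU_t(y,x)\ll1/q$, so
$$\sum_{y'}|\Theta'(y,y')|\le M\sum_{(x,x')\in\Gamma}\mathbb E_tU_t(y,x)\,|\Theta(x,x')|\ll\frac{\operatorname{tr}\Theta}{q}.$$
The column sums obey the same bound, and Fact A.1 finishes the proof. ∎

Fix this partition from now on, and set
$$Z_t=\frac1{2M}\begin{pmatrix}0&R_t^*\\R_t&0\end{pmatrix}.$$
This matrix is symmetric, and its absolute row sums are at most $1$.

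**Corollary 5.3.** *Let $\Pi,\Pi'$ be orthogonal projections on $\mathbb R^F\oplus\mathbb R^F$, with $\operatorname{rank}\Pi\le m\le 2q$.*

1. *If also $\operatorname{rank}\Pi'\le m$, then $\mathbb E_t\|\Pi'Z_t\Pi\|_2^2\ll m(m/q)^{1/8}$.*
2. *If $\Pi'\le\Theta$ in the semidefinite order, and $\Theta$ has absolute row sums at most $q^{1/16}$, then*
$$\mathbb E_t\|\Pi'Z_t\Pi\|_2^2\ll\frac{m\operatorname{tr}\Theta}{q}+m^{1/2}q^{7/16}.$$

*Proof.* We may assume that $m\ge1$. We estimate $\|\Pi Z_t\Pi'\|_2$, which is the same norm. By symmetry it suffices to treat the block $R_t$.

Let $\Theta_1$ be the diagonal block of $\Pi'$ on the source of $R_t$, and let $\Theta_2$ be the diagonal block of $\Pi$ on its target. With $P^\perp=1-P$ we have $R_t=U_tP^\perp+P^\perp U_tP$. Therefore
$$\mathbb E_t\operatorname{tr}(\Theta_2R_t\Theta_1R_t^*)\le2\langle\Phi(P^\perp\Theta_1P^\perp),\Theta_2\rangle+2\langle\Phi^*(P^\perp\Theta_2P^\perp),P\Theta_1P\rangle.$$

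In case (1), the matrices $\Theta_i$ and their compressions are positive contractions of trace at most $m$. Proposition 5.2 bounds each term by
$$O\big(m^2/q+m^{1/2}(q^{-1/8}m^{1/2}+q^{-1/4}m^{3/4})\big),$$
which suffices.

In case (2), replace $\Theta_1$ by the corresponding block of $\Theta$. The matrix $P^\perp\Theta_1P^\perp$ has absolute row sums $O(q^{1/16})$. So its Hilbert–Schmidt norm is $O(q^{9/16})$ and its $|\cdot|_1$-norm is $O(q^{17/16})$. Proposition 5.2 gives the required bound for the first term. The second is $\ll\operatorname{tr}(P\Theta_1P)\ll q^{1/16}$, because $P$ has bounded rank. ∎

## 6. Algebraic regularity lemma in bounded degree

**Theorem 6.1.** *Under Assumption 4.1, conclusion (2) of Theorem 1.1 holds.*

*Proof.* We may assume that $r\ge3$. Put
$$n=\Big\lfloor\frac{\log q}{16\log r}\Big\rfloor,\qquad\delta=e^{-n/4}.$$
If $n=0$, the permitted exceptional proportion exceeds $1$. So assume that $n\ge1$. Then
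$$q^{-1/64}\le\delta\le q^{-1/(128\log r)}.$$

Let $H_j=Z_{t_1}+\dots+Z_{t_j}$. Let $\Pi_j(b)$ be the spectral projection of $H_j$ for the interval $(b+3j/\sqrt r,\infty)$, and put $m(b)=\max_{j\le r}\operatorname{rank}\Pi_j(b)$. For $a\ge0$ and $b\ge a+2\sqrt r$, Lemma A.3 gives
$$m(b+1)\le r\sum_{j=1}^r\|\Pi_{j-1}(a)Z_{t_j}\Pi_{j-1}(b)\|_2^2.\tag{6.1}$$
The projections in the $j$th term are independent of $t_j$. We use this to bring $m(b)$ down to zero while keeping $b=O(\sqrt r)$.

**Step 1.** By Lemma 4.2, there is a $\lambda$ with $\sqrt r\le\lambda\ll\sqrt r$ such that the matrices $\Theta_j=(H_j/\lambda)^{2n}$ satisfy $\mathbb E\operatorname{tr}\Theta_j\le q\delta^4$. Let $\mathcal E$ be the event that $\operatorname{tr}\Theta_j\le q\delta^2$ for every $j\le r$. It fails with probability at most $r\delta^2$.

For every choice of parameters, $\Pi_j(\lambda)\le\Theta_j$, and the absolute row sums of $\Theta_j$ are at most $(r/\lambda)^{2n}\le q^{1/16}$.

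**Step 2.** Fix numbers $b\ge\lambda+2\sqrt r$ and $q^{15/16}\le m\le2q$. Take $a=\lambda$ in (6.1). On the event $\mathcal E\cap\{m(b)\le m\}$, we may multiply the $j$th term by the indicator of
$$\operatorname{tr}\Theta_{j-1}\le q\delta^2\quad\text{and}\quad\operatorname{rank}\Pi_{j-1}(b)\le m.$$
This indicator depends only on $t_1,\dots,t_{j-1}$. Conditioning on these parameters and using Corollary 5.3(2), we find that the modified term has expectation
$$\ll m\delta^2+mq^{-1/32}\ll m\delta^2.$$
By Markov's inequality,
$$\mathbb P\big(\mathcal E,\ m(b)\le m,\ m(b+1)>\delta m\big)\ll r^2\delta.$$

Start from $b=\lambda+2\sqrt r$ and $m=2q$, and apply this $O(\log r)$ times. Each application raises $b$ by only $1$. We obtain a number $b_1=O(\sqrt r)$ such that $m(b_1)\le q^{15/16}$ outside an event of probability $O(r^3\delta)$.

**Step 3.** Fix $a\ge0$ and $0<m\le q^{15/16}$. Take $b=a+2\sqrt r$ in (6.1), and argue in the same way with Corollary 5.3(1). Since $(m/q)^{1/8}\le q^{-1/128}$, we get
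$$\mathbb P\big(m(a)\le m,\ m(a+2\sqrt r+1)>q^{-1/256}m\big)\ll r^2q^{-1/256}.$$
Start from $a=b_1$ and $m=q^{15/16}$. After $241$ applications we reach a number $b_2=O(\sqrt r)$ with $m(b_2)<1$.

Thus, outside an event of probability $O(r^3q^{-1/(256\log r)})$, the largest eigenvalue of $H_r$ is at most $b_2+3\sqrt r$. That eigenvalue is $\|U-PUP\|/2M$. ∎

*Proof of Theorem 1.1.* Let $s=\dim T$. Since $|E|\le Mq|T|$, Fact 2.1 places $E$ in an algebraic set of bounded complexity and dimension at most $s+1$. If a component $V$ has $\dim(E\cap V)\le s$, replace it by an algebraic set of bounded complexity and dimension at most $s$ containing $E\cap V$.

Each remaining component $V$ of dimension $s+1$ has $|E\cap V|\gg q|T|$, so its generic point $(x,y,t)$ is a generic point of $E$. Hence $(x,t)$ and $(y,t)$ have transcendence degree $s+1$, while $t$ has transcendence degree at most $s$. So $V$ is a family of correspondences. Its degree is bounded, and therefore less than $p$.

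If one of these families is of affine type, we have (1). Otherwise Theorem 6.1 gives (2). ∎

We now show that affine structure does prevent regularity.

**Proposition 6.2.** *Suppose that conclusion (1) of Theorem 1.1 holds. Let $P$ be the averaging operator of any partition of $F$ into boundedly many definable sets. If $q$ is large in terms of $r$, then $\|U-PUP\|\gg r$ for a proportion $\gg1$ of the tuples in $T^r$.*

*Proof.* Take $\mathcal C,G,x_1,y_1,g$ as in Theorem 3.1(2). The loci $X',Y'\subseteq\mathbb P^1\times\mathcal C$ of $(x,x_1)$ and $(y,y_1)$ have bounded degree over both factors.

For a parameter $\tau$ with $\dim V_\tau\le1$, let $G_\tau$ be the set of $h\in G(k)$ with the following property: for all but finitely many $\xi\in\mathcal C(k)$, some $(a,b)\in V_\tau$ satisfies
$$(a,\xi)\in X',\qquad(b,h\xi)\in Y'.\tag{6.2}$$
The set $G_\tau$ is bounded, since it indexes components of a correspondence of bounded degree.

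Call $(a,b,\tau)\in V$ *good* if $\dim V_\tau\le1$ and (6.2) holds for some $\xi$ and some $h\in G_\tau$. This is a first-order condition of bounded complexity over an algebraically closed field, and it holds at the generic point. By quantifier elimination, it holds off a proper closed subset of bounded complexity. So, for a proportion $\gg1$ of the tuples, there are $\gg rq$ good edges with both ends in cells of dimension $1$.

Fix such a tuple, and apply Lemma A.2 to the $O(r)$ elements of $\bigcup_iG_{t_i}$ to get a set $\Psi$. For $z\in\mathcal C(k)$, let $A_z$ consist of the vertices in cells of dimension $1$ that are $X'$-related to a point of $\Psi z$. Define $B_z$ in the same way with $Y'$. These sets have size $O_r(1)$, and
$$\sum_z(|A_z|+|B_z|)\ll q|\Psi|.$$

One of our good edges, with data $\xi,h$, lies in $A_z\times B_z$ for $z=\psi^{-1}\xi$ whenever $\psi,h\psi\in\Psi$. These points $z$ are distinct unless a non-identity element of $\Psi\Psi^{-1}$ fixes $\xi$, which happens for only $O_r(1)$ edges. Hence $\sum_ze(A_z,B_z)\gg rq|\Psi|$.

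So some $z$ has $e(A_z,B_z)\gg r(|A_z|+|B_z|)>0$. On the other hand, $\langle PUP1_{A_z},1_{B_z}\rangle=O_r(1/q)$. ∎

## 7. Expander polynomials

*Proof of Theorem 1.2.* If $f$ does not depend on $x$, then it has the form (1.1) and the converse statement is immediate. So assume that it does. Then $y=f(x,t)$ defines a family of correspondences $V$ of degree at most $d<p$.

**Step 1: affine type implies (1.1).** Suppose that $V$ is of affine type. As shown in the proof of Theorem 3.1, it branches over neither variable, so Lemma 3.5 applies.

We have $k(x_1)\subseteq K(x)\cap\operatorname{acl}(x)=k(x)$, so $\mathcal C=\mathbb P^1$ by Lüroth's theorem. We also have $y\in k(y_1)$. The place $x=\infty$ is the only pole of $y$ in $K(x)$, and it restricts to $k$-points of $k(x_1)$ and $k(y_1)$. Choose the coordinates $x_1$ and $y_1$ to have their poles at these points. Then
$$x_1=R(x),\qquad y_1=\alpha R(x)+\beta,\qquad f=Q_0(y_1),$$
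with polynomials $R,Q_0$ over $k$ and $\alpha,\beta\in K$. Put $n=\deg Q_0\le d$. We may assume that $R$ is monic with $R(0)=0$, and that $Q_0$ has no term of degree $n-1$.

Both $\alpha^n$ and $Q_0(\beta)$ lie in $k(t)$, so $\alpha$ and $\beta$ are separable over $k(t)$. An automorphism of $K/k(t)$, extended to fix $x$, sends $y_1$ to $\zeta y_1+\eta$ with $\zeta,\eta\in K$, and it fixes $Q_0(y_1)$. Comparing the top two coefficients gives $\zeta^n=1$ and $\eta=0$.

The elements $\zeta$ with $Q_0(\zeta w)=Q_0(w)$ form the group of $m$th roots of unity for some $m$. So $Q_0(w)=Q(w^m)$, and both $\alpha^m$ and $\beta/\alpha$ lie in $k(t)$. Write $\beta/\alpha=b/a$ with coprime $a,b\in k[t]$. Then $y_1^m=c(aR+b)^m$ for some $c\in k(t)$. This element is integral over $k[x,t]$, and so is a polynomial. By Gauss's lemma, $c\in k[t]$. This proves (1.1).

**Step 2: expansion.** Suppose that $f$ is not of the form (1.1). Let $T$ be the set of $t\in F$ for which $f(\cdot,t)$ is non-constant. It omits at most $d$ elements. By Step 1, the graph of $f$ over $T$ satisfies Assumption 4.1.

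A uniform tuple in $F^r$ has a repetition or an entry outside $T$ with probability $O(r^2/q)$. So Theorem 6.1 gives $\|U-PUP\|\ll\sqrt r$ for all sets $B\subseteq T$ of size $r$ outside an exceptional collection of the stated proportion.

Given $A$, remove the cells of dimension $0$ from $A$ and from $f(A,B)$. If $|A|$ exceeds a suitable constant, at least $r|A|/2$ edges remain between the two sets. Between cells of dimension $1$, the entries of $PUP$ are $O(r/q)$. Hence
$$r|A|\ll\frac{r\,|A|\,|f(A,B)|}{q}+\sqrt{r\,|A|\,|f(A,B)|},$$
and so $|f(A,B)|\gg\min(q,r|A|)$.

**Step 3: the converse.** Suppose that (1.1) holds. For each $\tau\in F$ we can write $f(x,\tau)=Q_0(\alpha_\tau R(x)+\beta_\tau)$ with $\alpha_\tau,\beta_\tau\in k$, where $R$ and $Q_0$ are normalised as in Step 1. At most $d$ values of $\tau$ have $\alpha_\tau=0$.

For any other $\tau$, the monic multiple of $f(x,\tau)$ agrees with $(R+\beta_\tau/\alpha_\tau)^n$ in all degrees at least $(n-1)\deg R$. Since $p\nmid n$, this determines the monic polynomial $R+\beta_\tau/\alpha_\tau$, which therefore lies in $F[x]$. The leading coefficient confines $\alpha_\tau$ to $n$ cosets of $F^\times$. Consequently $R\in F[x]$ and
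$$f(x,\tau)=Q_0\big(\theta_\tau\, g_\tau(R(x))\big),$$
where $g_\tau$ is an invertible affine map of $F$ and $\theta_\tau$ takes at most $n$ values.

Apply Lemma A.2 to the maps $g_\tau$ with $\tau\in B$ to get a set $\Psi$. The function $z\mapsto\sum_{\psi\in\Psi}|R^{-1}(\psi z)|$ on $F$ has mean $|\Psi|$ and is at most $d|\Psi|$. So it is at least $|\Psi|/2$ for at least $q/2d$ values of $z$.

The map $\psi\mapsto\psi z$ is injective for all but $O_r(1)$ values of $z$, and each set $\Psi z$ meets $\Psi z'$ for only $O_r(1)$ values of $z'$. For large $q$ we can therefore choose $\ell$ disjoint sets $\Psi z$, each with $|R^{-1}(\Psi z)|\ge|\Psi|/2$. Let $A$ be the union of their preimages. Then $\ell\le|A|\le d\ell|\Psi|$, and
$$|f(A,B)|\le\tfrac32 n\ell|\Psi|+d\le4d|A|.\qquad∎$$

**Example 7.1.** Let $p$ be odd and let $f=x^2+tx$. For a polynomial of the form (1.1) that is quadratic in $x$, either the critical point or the critical value is independent of $t$. Here they are $-t/2$ and $-t^2/4$. So, for almost every $B$ of a given size and every $A$ larger than an absolute constant,
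$$|\{a^2+ab:a\in A,\ b\in B\}|\gg\min(q,|A||B|).$$
Exchanging the variables gives $tx+t^2$. This polynomial is still a moderate expander in the sense of [Ta1], but it has the form (1.1), and the conclusion fails for it.

## Appendix A. Inequalities

**Fact A.1** (Schur's test). *A matrix with absolute row sums at most $a$ and absolute column sums at most $b$ has norm at most $\sqrt{ab}$.*

**Lemma A.2.** *For any elements $g_1,\dots,g_r$ of a metabelian group, there is a non-empty subset $\Psi$ of size $O_r(1)$ with $\sum_i|g_i\Psi\setminus\Psi|\le|\Psi|/2$.*

*Proof.* The free metabelian group of rank $r$ is amenable, so it contains such a set. The pushforward $\phi$ of its indicator satisfies $\sum_i\|(g_i\phi-\phi)_+\|_{\ell^1}\le\|\phi\|_{\ell^1}/2$. Writing $\phi$ as a sum of indicators of the sets $\{\phi\ge j\}$ shows that one of these sets works. ∎

**Lemma A.3.** *Let $Z_1,\dots,Z_r$ be symmetric matrices of norm at most $1$, and put $g=\sqrt r$. Let $\Pi_j(b)$ be the spectral projection for $(b,\infty)$ of*
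$$N_j=Z_1+\dots+Z_j-(3j/g)I.$$
*If $a\ge0$ and $b\ge a+2g$, then for every $j\le r$,*
$$\operatorname{rank}\Pi_j(b+1)\le r\sum_{i=1}^j\|\Pi_{i-1}(a)Z_i\Pi_{i-1}(b)\|_2^2.$$

*Proof.* The left side vanishes for $j=0$. For the inductive step, write $Z=Z_j$, $\Pi=\Pi_{j-1}(b)$ and $\Pi'=\Pi_{j-1}(a)$. Let $L$ be spanned by the range of $\Pi_{j-1}(b+1)$ and by the right singular vectors of $\Pi'Z\Pi$ with singular value greater than $1/g$. Then
$$\dim L\le\operatorname{rank}\Pi_{j-1}(b+1)+r\|\Pi'Z\Pi\|_2^2.$$

Let $v$ be a unit vector orthogonal to $L$. Write $v=u+u'+w$ with $u=\Pi v$ and $u+u'=\Pi'v$. The spectral decomposition of $N_{j-1}$ gives
$$\langle N_{j-1}v,v\rangle\le b+1-|u'|^2-2g|w|^2.$$
Since $|\Pi'Zu|\le1/g$, we also have
$$\begin{aligned}\langle Zv,v\rangle&=\langle Zu,u+2u'\rangle+\langle Zu',u'\rangle+2\langle Z(u+u'),w\rangle+\langle Zw,w\rangle\\&\le\frac2g+|u'|^2+\Big(\frac1g+g|w|^2\Big)+|w|^2.\end{aligned}$$
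Adding these, and using $g\geq 1$, gives $\langle N_jv,v\rangle\le b+1$. By the min–max principle, $\operatorname{rank}\Pi_j(b+1)\le\dim L$. ∎
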